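\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}

\title{Harmonic Maass forms and algebraic independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
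The holomorphic coefficients of fundamental index of the weight $1/2$ harmonic Maass form attached to a rational elliptic curve are transcendental exactly when the corresponding central $L$-derivatives do not vanish. We show that each transcendental one is algebraically independent of every other, with at most one exception, and of the Petersson norm of the shadow. This follows from a theorem on periods of differentials of the third kind on arbitrary curves over fields of transcendence degree one.
\end{abstract}

\maketitle

\section{Introduction}

Ramanujan's mock theta functions have integral coefficients, but most harmonic Maass forms of weight $1/2$ behave differently. Bruinier and Ono \cite{BO} proved that the transcendence of their holomorphic coefficients detects the non-vanishing of central derivatives of twisted Hecke $L$-functions. Bruinier \cite{Br} then expressed these coefficients as quotients of periods, with a differential of the third kind in the numerator. Formulas of this type in other weights are given in \cite{ABS}.

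The linear relations over $\Qb$ among periods of curves are completely known, see \cite{HW}. Little is known about their polynomial relations, especially for differentials of the third kind; see Waldschmidt's appendix to \cite{Be}. In this paper we prove an algebraic independence theorem for such periods and apply it to harmonic Maass forms.

Let $E$ be an elliptic curve over $\Q$ of conductor $N$. Let $G\in S_2(N)$ be its newform, with Fricke eigenvalue $\eps$, and let $g$ be a vector valued newform of weight $3/2$ with rational coefficients which corresponds to $G$. There is a harmonic Maass form $f$ of weight $1/2$ with rational principal part and shadow $\xi(f)=\|g\|^{-2}g$, see \cite[Section 3.3]{Br}.

We call a fundamental discriminant $\Delta\neq1$ \emph{admissible} if $\eps\Delta>0$ and $\Delta\equiv r^2\pmod{4N}$ for some $r$. We fix one such $r$ for each $\Delta$, and write $c(\Delta)=c^+(|\Delta|,r)$ for the coefficient of the holomorphic part of $f$. Put
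\[
\calD=\{\Delta \text{ admissible};\ L'(G,\chi_\Delta,1)\neq0\}.
\]
This set is infinite \cite{FH}. By \cite{BO}, the number $c(\Delta)$ is transcendental for $\Delta\in\calD$, and rational for all other admissible $\Delta$.

\begin{theorem}\label{thm:main}
With this notation, the following hold.
\begin{enumerate}
\item[(i)] For any $\theta\in\C$, there are at most two $\Delta\in\calD$ such that $c(\Delta)$ is algebraic over $\Q(\theta)$. In particular, if $\Delta\in\calD$, then $c(\Delta)$ and $c(\Delta')$ are algebraically independent for all $\Delta'\in\calD\setminus\{\Delta\}$ with at most one exception.
\item[(ii)] For every $\Delta\in\calD$, the numbers $c(\Delta)$ and $\|g\|^2$ are algebraically independent.
\item[(iii)] Let $\Delta_1,\dots,\Delta_\ell\in\calD$ be distinct, and let $K\subset\C$ be a field of transcendence degree at most one. Then $1,c(\Delta_1),\dots,c(\Delta_\ell)$ span a $K$-vector space of dimension at least $\ell/2$.
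\end{enumerate}
\end{theorem}

For instance, the form $f=q^{-3}+\dots$ belonging to the curve $y^2=4x^3-4x+1$ of conductor $37$ has the coefficients
\[
c(12)=-0.48852723\dots,\quad c(21)=-0.17273925\dots,\quad c(28)=0.67819399\dots.
\]
At least two of the three pairs formed from these numbers are algebraically independent. A version of (i) and (ii) for arbitrary newforms of weight $2$ is given in Theorem~\ref{thm:newform}.

We deduce Theorem \ref{thm:main} from a result on abelian varieties (Theorem \ref{thm:ab}). For curves it has the following consequence.

\begin{theorem}\label{thm:curve}
Let $X^\circ$ be a smooth connected affine curve over $\Qb$, and let $C\in H_1(X^\circ(\C),\Z)$. Let $\Pi\subset\C$ be the space of periods over $C$ of all regular differentials on $X^\circ$ defined over $\Qb$. For every field $K\subset\C$ of transcendence degree at most one, we have
\[
\dim_K (K\cdot\Pi)\geq \tfrac12\dim_{\Qb}\Pi .
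\]
\end{theorem}

The factor $1/2$ cannot be improved. To see this, take a once punctured elliptic curve, with period $\omega$ and quasi-period $\eta$ over $C$, and $K=\Qb(\eta/\omega)$.

The closest earlier results are two theorems of Chudnovsky \cite[Chapter 7]{Ch}. They state that $\eta/\omega$ is algebraically independent of $\pi/\omega$, and of $\zeta(u)-\eta u/\omega$ if $u$ is an elliptic logarithm of an algebraic point of infinite order. Both are special cases of Theorem \ref{thm:ab}, see Section \ref{sect:ec}. For other work on algebraic groups in transcendence degree one we refer to Tubbs \cite{Tu} and to Roy and Waldschmidt \cite{RW}.

The proof uses Gelfond's method. As in \cite{W2}, the auxiliary function is made small by the box principle. The use of periodicity to reduce the number of conditions goes back to \cite{Ch} and, in several variables, to \cite{PW}. Here we work on a hyperplane which contains all periods up to a group of rank one. We arrange that every transcendental direction of differentiation lies in a vector subgroup. Along this subgroup the auxiliary function is a polynomial, which keeps the degree in the transcendental quantities small.

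\begin{remark}
Grothendieck's period conjecture predicts that all the $c(\Delta)$ with $\Delta\in\calD$ are algebraically independent. We do not prove this. Our method neither removes the possible exception in (i) nor produces three algebraically independent coefficients.
\end{remark}

In Section \ref{sect:per} we prove the results on periods. In Section \ref{sect:hmf} we apply them to twisted Heegner divisors. In Section \ref{sect:ec} we specialize to elliptic curves and prove Theorem \ref{thm:main}.

\section{Periods of the third kind}\label{sect:per}

We first recall some facts about universal vector extensions, see \cite{MM}, \cite{Co}. Let $A$ be an abelian variety of dimension $d$ over $\Qb\subset\C$, and let
\[
0\longrightarrow V_A\longrightarrow A^\natural\longrightarrow A\longrightarrow0
\]
be its universal vector extension. The $\Qb$-vector space $H_A=\Lie A^\natural$ has dimension $2d$ and contains $V_A$ as a subspace of dimension $d$. The exponential map $H_A\otimes\C\to A^\natural(\C)$ is surjective, and its kernel $\Lambda_A\cong H_1(A(\C),\Z)$ spans $H_A\otimes\C$. Every homomorphism from $A^\natural$ to a vector group is zero. If $B\subset A$ is an abelian subvariety, then $B^\natural\subset A^\natural$, $H_{A/B}=H_A/H_B$ and $V_{A/B}=V_A/V_B$.

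We call $u\in H_A\otimes\C$ a \emph{logarithm} if $\exp(u)\in A^\natural(\Qb)$, and we write $[u]$ for the image of $\exp(u)$ in $A(\Qb)$. The logarithms with $[u]=0$ form the group $V_A+\Lambda_A$.

A \emph{period form} is a $\C$-linear form $\gamma$ on $H_A\otimes\C$ with $\gamma(\Lambda_A)\subset2\pi i\Q$. It is \emph{non-degenerate} if $\gamma(H_B)\neq0$ for all abelian subvarieties $B\neq0$. For any period form $\gamma\neq 0$ there is a largest $B$ with $\gamma(H_B)=0$, and $\gamma$ induces a non-degenerate period form on $A/B$. We denote this quotient by $A_\gamma$.

\begin{theorem}\label{thm:ab}
Let $d\geq1$, and let $\gamma$ be a non-degenerate period form on $A$. Let $u_1,\dots,u_\ell$ be logarithms such that $[u_1],\dots,[u_\ell]$ are linearly independent over $\Z$. Let $K\subset\C$ be a field of transcendence degree at most one, and let $\calV$ be the $K$-span of $\gamma(H_A)$ and $\gamma(u_1),\dots,\gamma(u_\ell)$. Then
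\[
\dim_K\calV\geq d+\frac\ell2,\qquad \dim_K(\calV+K\pi)\geq d+1+\frac\ell2 .
\]
\end{theorem}

Enlarging $K$ does not increase these dimensions. So we assume from now on that $K$ is algebraically closed and has transcendence degree exactly one.

Let $J$ be the Jacobian of a smooth projective curve $X$ over $\Qb$. Then $J^\natural(\Qb)$ is the group of differentials of the third kind over $\Qb$ (with integral residues) modulo logarithmic differentials. We have $H_J=H^1_{\mathrm{dR}}(X)$, and $V_J$ is the space of differentials of the first kind. A class $C\in H_1(X(\C),\Z)$ defines the period form $\gamma=\int_C$. If $u$ is a logarithm of the class of a differential $\psi$ of the third kind, then $[u]$ is the class of its residue divisor, and
\begin{equation}\label{eq:third}
\int_C\psi\equiv\gamma(u)\pmod{2\pi i\Z}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:curve}, assuming Theorem \ref{thm:ab}]
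Let $X$ be the smooth completion of $X^\circ$. If $\gamma=\int_C$ vanishes on $H_J$, then $\Pi\subset\Qb\pi$ and the assertion is clear. Otherwise put $A=J_\gamma$ and $d=\dim A$. Let $\ell$ be the rank of the image in $A$ of the group of degree $0$ divisors supported on $X\setminus X^\circ$. By \eqref{eq:third}, the space $\Pi+\Qb\pi$ is spanned by $\pi$, $\gamma(H_A)$ and $\ell$ numbers $\gamma(u_i)$ as in Theorem \ref{thm:ab}. So it has dimension at most $2d+\ell+1$, and its $K$-span has dimension at least $d+1+\ell/2$. This proves the assertion if $\pi\in\Pi$. If $\pi\notin\Pi$, we subtract $1$ from both bounds.
\end{proof}

\subsection{An algebraic group}\label{sect:group}

The rest of this section contains the proof of Theorem~\ref{thm:ab}. We treat the two inequalities together. For the first we put $\delta=0$ and $I=\{1,\dots,\ell\}$. For the second we put $\delta=1$ and $I=\{0,\dots,\ell\}$, and we choose $u_0\in\Lambda_A$ with $\gamma(u_0)\neq0$. Let $k$ be the dimension of the $K$-span of $\gamma(H_A)$ and the $\gamma(u_i)$ for $i\in I$, and put
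\[
n=2d+\ell+2\delta .
\]
The theorem asserts that $2k\geq n$. We suppose that
\begin{equation}\label{eq:counter}
2k\leq n-1,
\end{equation}
and that $n$ is minimal among all counterexamples $(A,\gamma,\delta,(u_i))$.

View $H_A$ as a vector group, and put
\[
\calG=A^\natural\times H_A\times\mathbb{G}_a^I,\qquad \frakg=\Lie\calG=H_A\oplus H_A\oplus\Qb^I,\qquad \nu=\dim\calG .
\]
The group $\calG$ is an extension of $A$ by the vector group $L=V_A\oplus H_A\oplus\Qb^I$, and its period lattice is $\Lambda=\Lambda_A$. Subscripts will indicate extension of scalars. We write $z(x)$ for the image of $x\in\frakg_\C$ in $\Lie A_\C\cong\C^d$. Define a linear form on $\frakg_\C$ by
\[
\Phi(v,v',t)=\gamma(v-v')-\sum_{i\in I}t_i\gamma(u_i).
\]
Let $\calH$ be its kernel, and let $W\subset\calH$ be the $\C$-span of $\calH\cap\frakg_K$. Then
\begin{equation}\label{eq:quot}
\frakg_\C/W\cong\Phi(\frakg_K)\otimes_K\C
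\end{equation}
has dimension $k$. The space $W$ contains all $(v,v,0)$, and these vectors surject onto $\Lie A_\C$. Hence $W$ has a basis $w_1,\dots,w_{\nu-k}$ with
\begin{equation}\label{eq:basis}
w_1,\dots,w_d\in\frakg,\qquad w_{d+1},\dots,w_{\nu-k}\in L_K .
\end{equation}
For $a\in\Z^I$ we put
\[
u(a)=\sum_{i\in I} a_iu_i,\qquad x_a=(u(a),0,a)\in\calH,\qquad Q_a=\exp(x_a)\in\calG(\Qb).
\]

We use Serre's embedding of $\calG$ into a projective space over $\Qb$, see \cite{Se}, \cite{PW}. We fix a number field over which $\calG$, the embedding and all the $Q_a$ are defined. The letter $c$ denotes positive constants which depend only on the fixed data and may change from line to line. The exponential map is given by a tuple $\varphi=(\varphi_0,\dots,\varphi_s)$ of entire functions on $\frakg_\C$ with $\varphi_0(0)\neq0$, and we have:
\begin{enumerate}
\item[(a)] On every coset of $L_\C$, the $\varphi_j$ are polynomials of degree at most $c$. For $\lambda\in\Lambda$ we have $\varphi(x+\lambda)=j_\lambda(z(x))\varphi(x)$, where $j_\lambda$ is entire and has no zeros.
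\item[(b)] We have $\bigl|\log\max_j|\varphi_j(x)|\bigr|\leq c(1+|x|^2)$.
\item[(c)] The logarithmic height of $Q_a$ is at most $c\bigl(1+a_1^2+\dots+a_\ell^2+\log(1+|a_0|)\bigr)$.
\end{enumerate}
The dependence on $a_0$ is logarithmic, since $\exp(u_0)=0$ and so $a_0$ only affects a coordinate of $\mathbb{G}_a^I$. If $\delta=0$, all references to $a_0$ are to be omitted.

\subsection{The auxiliary function}

Choose monomials which form a basis of the degree $m$ part of the homogeneous coordinate ring of $\calG$. Let $\calP_m$ be their $\C$-span, with the hermitian norm for which they are orthonormal. For large $m$ we have $c^{-1}m^\nu\leq\dim\calP_m\leq cm^\nu$. For $P\in\calP_m$ we put $F_P=P\circ\varphi$.

We need Bombieri's Schwarz lemma (\cite{Bom}, see also \cite[Chapter 7]{W1}). Let $F\neq0$ be entire on $\C^d$, and let $|F|_\varrho$ be its maximum modulus on the ball of radius $\varrho$. Let $\vartheta_F(\varrho)$ be the area of its divisor in this ball, divided by the volume of the ball of radius $\varrho$ in $\C^{d-1}$. The lemma states that
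\[
\log|F|_\varrho\leq\log|F|_{b\varrho}-\vartheta_F(\varrho),
\]
with a constant $b>1$ depending only on $d$.

Suppose that $\varrho$ is large and that $F$ vanishes to order at least $t$ at all points of the lattice $z(\Lambda)$ in the ball of radius $\varrho$. By Lelong's inequality, a ball of fixed small radius around such a point contributes at least $c^{-1}t$ to the area. There are at least $c^{-1}\varrho^{2d}$ disjoint balls of this kind inside the large ball. Hence
\begin{equation}\label{eq:schwarz}
\log|F|_\varrho\leq\log|F|_{b\varrho}-c^{-1}t\varrho^2 .
\end{equation}

\begin{lemma}\label{lem:small}
For all large $m$ and $R$, there is a subspace $\calP'\subset\calP_m$ of codimension at most $cRm^{\nu-1}$ such that
\[
|F_P(x)|\leq\|P\|e^{-mR^2}\qquad\text{for all $P\in\calP'$ and $x\in\calH$ with $|x|\leq R$.}
\]
\end{lemma}

\begin{proof}
The hyperplane $\calH$ surjects onto $\Lie A_\C$. So it has linear coordinates $(z,y)$, where $z=z(x)\in\C^d$ and $y\in\C^{\nu-1-d}$. By (a), on $\calH$ we have
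\[
F_P(z,y)=\sum_{|\mu|\leq cm}F_{P,\mu}(z)\,y^\mu,
\]
with at most $cm^{\nu-1-d}$ entire functions $F_{P,\mu}$. Let $\kappa$ be a positive integer, to be fixed below. We say that $\lambda\in\Lambda$ is a \emph{zero} of $P$ if all $F_{P,\mu}$ vanish to order at least $\kappa m$ at $z(\lambda)$.

An element $\lambda_0$ of $\Lambda_0=\Lambda\cap\ker\gamma$ lies in $\calH$. If $(z_0,y_0)$ are its coordinates, then
\[
F_P(z+z_0,y+y_0)=j_{\lambda_0}(z)^mF_P(z,y).
\]
Thus the set of zeros of $P$ is a union of cosets of $\Lambda_0$.

Let $\varrho=cR$ be such that $|z|,|y|\leq\varrho$ whenever $|x|\leq R$. Since $\Lambda/\Lambda_0\cong\Z$, the $\lambda$ with $|z(\lambda)|\leq\varrho$ lie in at most $cR$ cosets. Let $\calP'$ be the space of those $P$ for which all these $\lambda$ are zeros. Its codimension is at most $cR(\kappa m)^dm^{\nu-1-d}$.

By (b) and Cauchy's inequality in $y$, we have $|F_{P,\mu}|_{b\varrho}\leq\|P\|e^{cmR^2}$. We apply \eqref{eq:schwarz} to each $F_{P,\mu}$ and sum over $\mu$. For $P\in\calP'$ and $x\in\calH$ with $|x|\leq R$ this gives
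\[
|F_P(x)|\leq\|P\|\exp\bigl((c-c^{-1}\kappa)mR^2\bigr),
\]
where $c$ does not depend on $\kappa$. It remains to fix $\kappa$ large enough.
\end{proof}

Put $\alpha=1/(16n)$. For a large integer $m$ we set
\[
S=\lfloor m^{1/2-4\alpha}\rfloor,\quad T=mS^2,\quad h=m^{2-6\alpha},\quad R=m^{1-2\alpha},\quad U=m^{3-5\alpha}.
\]
As $m\to\infty$, we have
\begin{equation}\label{eq:sizes}
\begin{gathered}
T\log T=o(h),\qquad mh=o(U),\qquad RU=o(m^2h),\\
S^2=o(R),\qquad mS^4=o(U),\qquad U=o(mR^2).
\end{gathered}
\end{equation}
For $j\geq1$, let $\Sigma_j$ be the set of $a\in\Z^I$ with $0\leq a_0\leq jS^2$ and $0\leq a_i\leq jS$ for $i\geq1$. We fix a transcendental $\theta\in K$.

\begin{proposition}\label{prop:aux}
For all large $m$ there is a non-zero $P\in\calP_m$ with the following properties.
\begin{enumerate}
\item[(i)] Every coefficient of $P$ has the form $\sum_{j=0}^mp_j\theta^j$ with $p_j\in\Z$ and $|p_j|\leq e^h$.
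\item[(ii)] We have $|F_P(x_a+x)|\leq e^{-2U}$ for all $a\in\Sigma_\nu$ and all $x\in\calH$ with $|x|\leq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the polynomials as in (i) with all $p_j\geq0$. There are at least $\exp(c^{-1}hm^{\nu+1})$ of them, and their norms are at most $e^{2h}$. We project them to the orthogonal complement of the space $\calP'$ of Lemma \ref{lem:small}. The ball of radius $e^{2h}$ in this complement can be covered by $\exp(cRUm^{\nu-1})$ sets of diameter $e^{-3U}$. Since $RU=o(m^2h)$, two of the polynomials project into the same set.

Let $P$ be their difference. Then $P=P'+P''$, where $P'\in\calP'$, $\|P'\|\leq2e^{2h}$ and $\|P''\|\leq e^{-3U}$. The points in (ii) lie in $\calH$ and have norm at most $cS^2\leq R$. We apply Lemma \ref{lem:small} to $P'$ and (b) to $P''$. By \eqref{eq:sizes} we find
\[
|F_P(x_a+x)|\leq2e^{2h-mR^2}+e^{-3U+cmS^4}\leq e^{-2U}.\qedhere
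\]
\end{proof}

\subsection{The zero estimate}

For a multi-index $\tau=(\tau_1,\dots,\tau_{\nu-k})$, let $\partial^\tau$ be the corresponding derivative along the basis \eqref{eq:basis} of $W$.

\begin{proposition}\label{prop:zero}
If $m$ is large and $P\in\calP_m$ is non-zero, then $\partial^\tau F_P(x_a)\neq0$ for some $a\in\Sigma_\nu$ and some $\tau$ with $|\tau|\leq\nu T$.
\end{proposition}

\begin{proof}
Suppose not. Then $P$ vanishes to order at least $\nu T+1$ along $W$ at every sum of $\nu$ points $Q_a$ with $a\in\Sigma_1$, but it does not vanish identically on $\calG$. In this situation, Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph} gives a connected algebraic subgroup $\calG'\neq\calG_\C$ of $\calG_\C$ such that
\[
T^e\cdot Z\leq c\,m^{\nu-\dim\calG'}.
\]
Here $e=\dim W/(W\cap\frakg')$ with $\frakg'=\Lie\calG'$, and $Z$ is the number of classes modulo $\calG'$ of the $Q_a$ with $a\in\Sigma_1$. The constant depends only on the embedded group $\calG$.

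Put $k'=\dim(\frakg'+W)/W$. Then $\nu-\dim\calG'=e+k-k'$, and therefore
\begin{equation}\label{eq:zero}
S^{2e}Z\leq c\,m^{k-k'}.
\end{equation}

Let $B$ be the image of $\calG'$ in $A_\C$. It is an abelian subvariety, hence defined over $\Qb$. Let $d'$ be its dimension. Since $W$ surjects onto $\Lie A_\C$, we have $e\geq d-d'$.

Put $Y=\{a\in\Z^I;\ Q_a\in\calG'\}$. Let $\ell'$ and $\delta'$ be the ranks of the image and of the kernel of the projection $Y\to\Z^\ell$, $a\mapsto(a_1,\dots,a_\ell)$. Then $\ell'\leq\ell$ and $\delta'\leq\delta$. We put $n'=2d'+\ell'+2\delta'$. The space $\Q^I/Y_\Q$ has a basis consisting of $\ell-\ell'+\delta-\delta'$ standard vectors. If $\delta'<\delta$, we may include the vector of index $0$ in it. Hence $Z\geq S^{\ell-\ell'+2(\delta-\delta')}$, and \eqref{eq:zero} implies
\begin{equation}\label{eq:zero2}
S^{n-n'}\leq c\,m^{k-k'}.
\end{equation}

To bound $k'$ from below, we construct algebraic vectors in $\frakg'$. The group $\calG'$ is an extension of $B_\C$ by a vector group, so there is a homomorphism $B^\natural_\C\to\calG'$ over $B_\C$. It differs from the inclusion of $B^\natural_\C\times0\times0$ by a homomorphism to $L_\C$, which must be zero. Thus $\calG'$ contains $B^\natural_\C\times0\times0$, and
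\[
\gamma(H_B)\subset\Phi(\frakg'\cap\frakg).
\]

Next, let $a\in Y$. Then $[u(a)]\in B(\Qb)$, so there is a logarithm $v\in H_B\otimes\C$ with $[v]=[u(a)]$. Write $u(a)=v+p+\lambda$ with $p\in V_A$ and $\lambda\in\Lambda$. The point $Q_a-(\exp v,0,0)=(p,0,a)$ lies in the vector group $\calG'\cap L_\C$. Therefore
\begin{equation}\label{eq:vector}
(p,0,a)\in\frakg'\cap\frakg,\qquad \Phi(p,0,a)=-\gamma(v)-\gamma(\lambda).
\end{equation}
If $B\neq0$, then $\gamma(\Lambda_B)$ has finite index in $\gamma(\Lambda)$, because $\gamma$ is non-degenerate. After multiplying $a,v,p,\lambda$ by a positive integer and moving an element of $\Lambda_B$ from $\lambda$ to $v$, we may then assume that $\gamma(\lambda)=0$. So $\Phi(\frakg'\cap\frakg)$ contains $\gamma(v_1),\dots,\gamma(v_{\ell'})$, where the $v_j$ are logarithms on $B$ and the $[v_j]$ are linearly independent. If $B=0$, then $\ell'=0$. In both cases, if $\delta'=1$, we may take $a\neq0$ supported at the index $0$ and $v=p=0$. This shows that $\pi\in\Phi(\frakg'\cap\frakg)$ when $\delta'=1$.

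By \eqref{eq:quot}, the $K$-span of $\Phi(\frakg'\cap\frakg)$ has dimension at most $k'$. Suppose first that $n'<n$. Then $2k'\geq n'$. This follows from the minimality of $n$ if $B\neq0$, and from $n'=2\delta'$ if $B=0$. Together with \eqref{eq:counter} we get $k-k'\leq(n-n')/2-1/2$. On the other hand,
\[
S^{n-n'}\geq c^{-1}m^{(n-n')/2-4\alpha n}=c^{-1}m^{(n-n')/2-1/4}.
\]
For large $m$ this contradicts \eqref{eq:zero2}.

Hence $n'=n$. Then $B=A$, and $Y$ has finite index in $\Z^I$. By \eqref{eq:vector}, the space $\frakg'$ contains $H_A\oplus0\oplus\Qb^I$. So $\frakg'+W=\frakg_\C$, that is, $k'=k$. For large $m$, the inequality \eqref{eq:zero} now forces $e=0$. But then $\frakg'=\frakg_\C$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ab}}

We use Gelfond's criterion in the following form, which is contained in \cite{Bro}. Let $b\geq1$. Suppose that for all large $m$ there is a non-zero polynomial $q_m\in\Z[x]$ of degree $O(m)$ and logarithmic height $O(m^b)$, and that $m^{-b-1}\log|q_m(\theta)|\to-\infty$. Then $\theta$ is algebraic.

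Let $P$ be as in Proposition \ref{prop:aux}. Take $a$ and $\tau$ as in Proposition \ref{prop:zero}, with $|\tau|$ minimal for this $a$. Since $\partial^\tau F_P$ is not identically zero, (a) and \eqref{eq:basis} imply
\begin{equation}\label{eq:vertical}
\tau_{d+1}+\dots+\tau_{\nu-k}\leq cm .
\end{equation}

Choose $j$ with $|\varphi_j(x_a)|$ maximal, and put $\mathbf{x}=\varphi(x_a)/\varphi_j(x_a)$. This vector has entries in our fixed number field, and by (c) its height is at most $cS^2$. Put $\psi=\varphi/\varphi_0$. Fix finitely many systems of bihomogeneous polynomials which represent the addition on an open cover of $\calG\times\calG$. Let $\mathbf{A}$ be one which is valid at $(Q_a,0)$. Near $x=0$ we have
\[
\mathbf{A}(\mathbf{x},\psi(x))=\rho(x)\,\varphi(x_a+x)/\varphi_j(x_a),
\]
where $\rho$ is holomorphic, and $\rho(0)=\mathbf{A}_j(\mathbf{x},\psi(0))$ satisfies $0<|\rho(0)|\leq c$. By the minimality of $|\tau|$,
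\[
\beta:=\partial^\tau\bigl[P(\mathbf{A}(\mathbf{x},\psi))\bigr](0)=\rho(0)^m\varphi_j(x_a)^{-m}\,\partial^\tau F_P(x_a).
\]
Proposition \ref{prop:aux}(ii), Cauchy's inequality, (b) and \eqref{eq:sizes} give
\[
0<|\beta|\leq\exp(cmS^4+cT\log T-2U)\leq e^{-U}.
\]

We now estimate $\beta$ arithmetically. The function $P(\mathbf{A}(\mathbf{x},\psi))$ is a polynomial of degree at most $cm$ in $\theta$, $\mathbf{x}$ and $\psi$. The entries of $\psi$ belong to the coordinate ring of an affine neighborhood of $0$ in $\calG$. This ring is finitely generated and stable under the invariant derivations. Hence the derivatives at $0$ of order at most $\nu T$, along a fixed basis of $\frakg$, of the monomials of degree at most $cm$ in $\psi$ lie in a fixed number field. Their conjugates and a common denominator are bounded by $e^{cT\log T}$. The monomials in $\mathbf{x}$ satisfy the analogous bound $e^{cmS^2}$. By \eqref{eq:vertical}, the coordinates of $w_{d+1},\dots,w_{\nu-k}$ enter into $\beta$ with total degree at most $cm$, while $w_1,\dots,w_d$ are algebraic.

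We express all algebraic quantities in an integral basis. We obtain elements $\theta_1=\theta,\theta_2,\dots,\theta_r$ of $K$, independent of $m$, and a positive integer $D_m\leq e^{ch}$, such that $D_m\beta$ is a polynomial in the $\theta_i$ of degree at most $cm$ with integer coefficients bounded by $e^{ch}$.

The field $\Q(\theta_1,\dots,\theta_r)$ is finite over $\Q(\theta)$. Choose a non-zero $q\in\Z[\theta]$ such that all $q\theta_i$ are integral over $\Z[\theta]$. The norm of $q^{\lceil cm\rceil}D_m\beta$ to $\Q(\theta)$ is a non-zero element $q_m(\theta)$ of $\Z[\theta]$, of degree at most $cm$ and logarithmic height at most $ch$. All conjugates of $q^{\lceil cm\rceil}D_m\beta$ over $\Q(\theta)$ are bounded by $e^{ch}$. Therefore
\[
\log|q_m(\theta)|\leq-U+ch .
\]
Since $mh=o(U)$, Gelfond's criterion with $b=2-6\alpha$ shows that $\theta$ is algebraic. This contradiction proves Theorem \ref{thm:ab}.\qed

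\section{Coefficients of harmonic Maass forms}\label{sect:hmf}

We now apply Theorem \ref{thm:ab} to quotients of the Jacobian $J$ of $X=X_0(N)$. Let $G\in S_2(N)$ be any normalized newform, with Fricke eigenvalue $\eps$. Let $F_G$ be its totally real field of coefficients, and put $d=[F_G:\Q]$. Admissible discriminants and the set $\calD$ are defined as in the introduction.

\subsection{Heegner divisors and their periods}

As in \cite[Section 3.3]{Br}, let $g$ be a newform of weight $3/2$ over $F_G$ which corresponds to $G$. Let $f$ be a harmonic Maass form of weight $1/2$ with principal part over $F_G$ and $\xi(f)=\|g\|^{-2}g$. The last condition amounts to linear equations for the principal part, whose coefficients are Fourier coefficients of cusp forms (see \cite[Lemma 7.3]{BO}). So for each embedding $\sigma:F_G\to\R$ we may choose the form $f^\sigma$ belonging to $G^\sigma$ and $g^\sigma$ with the conjugate principal part.

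For admissible $\Delta$, let $c_\sigma(\Delta)$ be the coefficient $c^+(|\Delta|,r)$ of $f^\sigma$. Let $y_\sigma(\Delta)\in J(\Qb)\otimes\Qb$ be the class of the twisted Heegner divisor
\[
y_{\Delta,r}(f^\sigma)=\sum_{h\ (2N)}\ \sum_{n<0}\sigma(c^+(n,h))\,y_{\Delta,r}(n,h)
\]
of \cite[Section 3.2]{Br}, where the $c^+(n,h)$ are the coefficients of $f$. We use the following results.

\begin{theorem}[Bruinier--Ono, Bruinier]\label{thm:known}
Let $\Delta$ be admissible.
\begin{enumerate}
\item[(i)] The class $y_\sigma(\Delta)$ is $G^\sigma$-isotypical, and the Galois group of $\Q$, acting on $J(\Qb)$, multiplies it by $\chi_\Delta$. It is non-zero if and only if $\Delta\in\calD$.
\item[(ii)] There is a differential $\zeta$ over $\Qb$ with simple poles and residue divisor $y_{\Delta,r}(f^\sigma)$ with the following properties. It is $G^\sigma$-isotypical modulo $\Qb$-linear combinations of logarithmic differentials, and complex conjugation of its Fourier coefficients multiplies it by $\eps$. If $C_\sigma$ generates the $G^\sigma$-isotypical part of the $\eps$-eigenspace of complex conjugation on $H_1(X,\R)$, then
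\[
\Re\int_{C_\sigma}\zeta=\eps\sqrt\Delta\;c_\sigma(\Delta)\int_{C_\sigma}2\pi i\,G^\sigma(z)\,dz .
\]
\end{enumerate}
\end{theorem}

For (i) see \cite[Lemma 5.1 and Section 7]{BO}, and for (ii) see \cite[Theorem 3.3]{Br}.

The span of the $C_\sigma$ is defined over $\Q$. We fix a non-zero integral class $C$ in it. Its isotypical components are algebraic and conjugate to each other, hence all non-zero. So we may assume that $C=\sum_\sigma C_\sigma$. We put
\[
\gamma=\int_C,\qquad \Omega_\sigma=\int_C2\pi i\,G^\sigma(z)\,dz\neq0,\qquad \calV_0=\gamma(H_J)+\Qb\pi .
\]
Then $\gamma(V_J)=\sum_\sigma\Qb\,\Omega_\sigma$. The form $\gamma$ factors through the $d$-dimensional quotient $A_G$ of $J$ attached to $G$. The map $[u]\mapsto\gamma(u)$ extends to a $\Qb$-linear map
\[
\Theta:J(\Qb)\otimes\Qb\longrightarrow\C/\calV_0 .
\]

\begin{lemma}\label{lem:theta}
We have $\Theta(y_\sigma(\Delta))\equiv\eps\sqrt\Delta\,c_\sigma(\Delta)\,\Omega_\sigma\pmod{\calV_0}$.
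\end{lemma}

\begin{proof}
By \eqref{eq:third}, the left hand side is represented by $\int_C\zeta$. The projection to the $G^\sigma$-isotypical component is given by a Hecke operator with algebraic coefficients \cite[Proposition 2.2]{Br}. It takes $C$ to $C_\sigma$ and fixes $\zeta$ up to logarithmic differentials. Hence $\int_C\zeta\equiv\int_{C_\sigma}\zeta$ modulo $\Qb\pi$. Both $\zeta$ and $C_\sigma$ have sign $\eps$ under complex conjugation. So $\int_{C_\sigma}\zeta$ differs from its complex conjugate only by residues, that is, by an element of $\Qb\pi$. We may therefore replace it by its real part and apply Theorem \ref{thm:known}(ii).
\end{proof}

The variety $A_G$ need not be simple over $\Qb$. The next lemma shows that every quotient receives enough Heegner points.

\begin{lemma}\label{lem:rank}
Let $\Delta_1,\dots,\Delta_\ell\in\calD$ be distinct. There is a subspace $M\subset J(\Qb)\otimes\Q$ such that the $y_\sigma(\Delta_i)$ form a basis of $M\otimes\Qb$. For every quotient $A$ of $A_G$ over $\Qb$, the image of $M$ in $A(\Qb)\otimes\Q$ has dimension at least $\ell\dim A$.
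\end{lemma}

\begin{proof}
Let $b_1,\dots,b_d$ be a basis of $F_G$ over $\Q$. Then $y_\sigma(\Delta_i)=\sum_j\sigma(b_j)P_{ij}$, where the $P_{ij}\in J(\Qb)\otimes\Q$ do not depend on $\sigma$. Let $M$ be their span. The matrix $(\sigma(b_j))$ is invertible, so the $y_\sigma(\Delta_i)$ span $M\otimes\Qb$. They are non-zero and lie in distinct joint eigenspaces of the Hecke algebra and the Galois group. Hence they form a basis. It follows that $M$ maps isomorphically onto an $F_G$-stable subspace of $A_G(\Qb)\otimes\Q$ of dimension $\ell d$.

For an abelian subvariety $B\subset A_G$, let $r(B)$ be the dimension of $M\cap(B(\Qb)\otimes\Q)$. We have
\[
r(B+B')+r((B\cap B')^0)\geq r(B)+r(B').
\]
Hence, among the $B\neq0$ which maximize $r(B)/\dim B$, there is a largest one, say $B_1$. By uniqueness it is stable under $F_G$. The degree of a totally real field acting on a complex abelian variety divides its dimension, so $B_1=A_G$. Thus $r(B)\leq\ell\dim B$ for all $B$, which proves the lemma.
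\end{proof}

\begin{lemma}\label{lem:norm}
We have $\|g^\sigma\|^2\in\Qb^\times\cdot\Omega_\sigma/\pi$.
\end{lemma}

\begin{proof}
We omit $\sigma$. By \cite{FH} there is a fundamental discriminant $D\neq1$ which is a square modulo $4N$, with $\eps D<0$ and $L(G,\chi_D,1)\neq0$. By \cite[Theorem 3.2(1)]{Br}, this value is an algebraic multiple of $\pi^2\|G\|^2\|g\|^2(c^-)^2$, where $c^-$ is a coefficient of the non-holomorphic part of $f$. The identity $\xi(f)=\|g\|^{-2}g$ shows that $c^-\in\Qb\cdot\pi^{-1/2}\|g\|^{-2}$. Hence
\[
L(G,\chi_D,1)\in\Qb^\times\cdot\pi\|G\|^2/\|g\|^2 .
\]
Let $\Omega^+$ and $\Omega^-$ be the real and imaginary periods of $2\pi iG(z)\,dz$, with $\Omega^\eps=\Omega$. By \cite{Sh} we have $L(G,\chi_D,1)\in\Qb\,\Omega^{-\eps}$ and $\pi^2\|G\|^2\in\Qb\,\Omega^+\Omega^-$. The assertion follows.
\end{proof}

\subsection{Algebraic independence}

\begin{theorem}\label{thm:newform}
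Let $\sigma$ run through the embeddings of $F_G$.
\begin{enumerate}
\item[(i)] If $\Delta_1,\Delta_2,\Delta_3\in\calD$ are distinct, then the numbers $c_\sigma(\Delta_i)$ generate a field of transcendence degree at least two.
\item[(ii)] If $\Delta\in\calD$, then the numbers $c_\sigma(\Delta)$ and $\|g^\sigma\|^2$ generate a field of transcendence degree at least two.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $A=J_\gamma$. This is a quotient of $A_G$ of some dimension $d'\geq1$, and $\calV_0=\gamma(H_A)+\Qb\pi$. Let $\Delta_1,\dots,\Delta_\ell\in\calD$ be distinct. By Lemma \ref{lem:rank}, the space $M$ provides $\ell d'$ linearly independent points of $A(\Qb)$. By Lemma \ref{lem:theta}, the values of $\gamma$ on their logarithms lie in $\calV_0+\sum_{\sigma,i}\Qb\,c_\sigma(\Delta_i)\Omega_\sigma$. So Theorem \ref{thm:ab} gives
\begin{equation}\label{eq:key}
\dim_K\Bigl(K\calV_0+\sum_{\sigma,i}K\,c_\sigma(\Delta_i)\Omega_\sigma\Bigr)\geq d'+1+\frac{\ell d'}2
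\end{equation}
for every algebraically closed $K\subset\C$ of transcendence degree one.

If $K$ contains all $c_\sigma(\Delta_i)$, then the space on the left is $K\calV_0$. It has dimension at most $2d'+1$, so $\ell\leq2$. This proves (i).

If $K$ also contains all $\|g^\sigma\|^2$, then $\gamma(V_A)\subset K\pi$ by Lemma \ref{lem:norm}. In this case $K\calV_0$ has dimension at most $d'+1$, so $\ell=0$. This proves (ii).
\end{proof}

\section{Elliptic curves}\label{sect:ec}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $F_G=\Q$, so (i) and (ii) are the case $d=1$ of Theorem~\ref{thm:newform}. The space $\calV_0$ is spanned by $\Omega$, one quasi-period, and $\pi$. We drop the last two generators in \eqref{eq:key} and divide by $\Omega$. This gives (iii).
\end{proof}

For an arbitrary elliptic curve over $\Qb$, Theorem \ref{thm:ab} can be stated in classical terms. Let $\wp$ and $\zeta$ be the Weierstrass functions of a lattice with algebraic invariants. Let $\omega\neq0$ be a period and $\eta$ its quasi-period, and put
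\[
Z(u)=\zeta(u)-\frac\eta\omega u .
\]

\begin{corollary}\label{cor:weier}
Let $u_1,\dots,u_\ell$ be elliptic logarithms of algebraic points which are linearly independent over $\Z$. Over any field $K\subset\C$ of transcendence degree at most one, the numbers
\[
1,\quad \eta/\omega,\quad \pi/\omega,\quad Z(u_1),\ \dots,\ Z(u_\ell)
\]
span a space of dimension at least $2+\ell/2$. In particular, $Z(u_1)$ and $\pi/\omega$ are algebraically independent, and so are two of the numbers $Z(u_1),Z(u_2),Z(u_3)$.
\end{corollary}

\begin{proof}
The Lie algebra of the universal vector extension has algebraic coordinates $(z,w)$ in which the period lattice consists of the pairs of a period and its quasi-period, and in which $(u_i,\zeta(u_i))$ is a logarithm. By Legendre's relation, $\gamma(z,w)=\omega w-\eta z$ is a period form. We apply Theorem \ref{thm:ab} and divide by $\omega$. For $\ell=1$ the dimension is at least $3$, and for $\ell=3$ it is at least $4$. This gives the last two assertions.
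\end{proof}

The cases $\ell=0$ and $\ell=1$ also contain the two theorems of Chudnovsky quoted in the introduction.

\subsection{An example}

Let $E$ be the curve $y^2=4x^3-4x+1$. According to \cite[Table 2]{Br}, the Heegner points attached to $f=q^{-3}+\dots$ on the twists $y^2=4x^3-4\Delta^2x+\Delta^3$ for $\Delta=12,21,28$ are
\[
(1,-34),\qquad \bigl(-\tfrac{335}{36},-\tfrac{16183}{108}\bigr),\qquad(-31,-2).
\]
The curve $E$ has no rational isogeny of prime degree. So its twists have no non-zero rational torsion points, and these three points have infinite order. Thus $12,21,28\in\calD$.

By Theorem \ref{thm:main}, each of $c(12),c(21),c(28)$ is algebraically independent of $\|g\|^2$, and at least one of them is algebraically independent of any given transcendental number. If two of the three pairs of these coefficients were algebraically dependent, then all three would be algebraic over the field generated by one of them. This proves the statement made in the introduction.

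\end{document}
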